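\documentclass[11pt,fleqn]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\DeclareMathOperator{\ddim}{ddim}
\DeclareMathOperator{\sign}{sign}
\newcommand{\veps}{\varepsilon}
\newcommand{\etal}{{\it et al.\ }}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\title{Approximate nearest neighbor search for $\ell_p$-spaces\\ via medians and weight halving}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Bartal and Gottlieb showed that for $2<p<\infty$, a structure of polynomial size can find a
$2^{O(p)}$-approximate nearest neighbor among $n$ points of $\ell_p^d$ in time polynomial in
$d\log n$. We give a short, elementary proof of this theorem, using a single ternary search tree.
The same proof improves the approximation to $O(p)$, with query time $O(d\log n)$ and space
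$O(dn^{1+\veps})$ for any fixed $\veps>0$.
\end{abstract}

\section{Introduction}

Let $V$ be a set of $n$ vectors in $\ell_p^d$. A point of $V$ is a \emph{$c$-approximate nearest
neighbor} ($c$-ANN) of a query $q$ if it is at most $c$ times as far from $q$ as the closest point
of $V$. We wish to store $V$ in polynomial space so that a $c$-ANN can be found in time polynomial
in $d\log n$. This is possible with constant $c$ when $1\le p\le 2$ \cite{KOR00,HIM12}, and with
$c=O(\log\log d)$ when $p=\infty$ \cite{In01}.

For the norms in between, the main theorem of Bartal and Gottlieb \cite[Theorem 4.4]{BG15} achieves
$c=6p18^{p/2}$ with constant success probability. Assuming $d=\omega(\log n)$, its query time is
$O(d^2\log n)$ plus a term depending on the doubling dimension $\ddim$ of $V$, and its stated space
bound is $\min\{c^{O(\ddim)},O(n)\}\cdot O(dn\log\log d)$.

The simplest proof we know of, even for the polynomial space bound, is the streamlined version in
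\cite[Section 4]{KPS25} and \cite[Section 3.1]{KP26}. It reduces the problem to a fixed search
radius \cite{HIM12} and finds a rough answer with Chan's structure \cite{Ch98}. It then improves
the answer repeatedly, each time using upper and lower estimates for the Mazur map, dimension
reduction, and a Euclidean near neighbor structure.

\paragraph{Our contribution.}
In Section \ref{sec:tree} we give a proof that needs none of these tools. Its only subroutine is
median finding. Each node of our tree divides space into three parts, none holding more than half
the weight of the data. Unless the point stored at the node is already a good answer, the query and
its nearest neighbor are likely to fall in the same part. They will still be separated now and
then, so we do not discard the points of the other two parts, but only halve their weights.
The total weight then decays geometrically along every path, and the nearest neighbor is lost only
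after many separations.

The result is Theorem \ref{thm:main}. One instance of it returns a $108p$-ANN in time $O(d\log n)$,
with space and preprocessing time $O(dn^{1.9})$. Since $108p\le 6p18^{p/2}$, this proves the theorem
of Bartal and Gottlieb for general point sets. It also answers the question of Krauthgamer,
Petruschka and Sapir \cite{KPS25}, who asked for $O(p)$-approximation with polynomial space and
query time polynomial in $d\log n$. In Section \ref{sec:ddim} we recover the remaining case of the
space bound, for sets of low doubling dimension. Only that section uses a net hierarchy.

\subsection{Related work}

As reported in \cite{BG15}, Naor and Rabani independently obtained approximation $2^{O(p)}$.
With query time polynomial in $d\log n$, the approximation was later improved to $p^{O(1)}$ in space
$n^{O(\log p)}$ \cite{KPS25}, and to $p^{O(1)+\log\log p}$ in polynomial space \cite{KP26}.
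Approximation $O(p/\veps)$ was known with query time about $n^{\veps}$ \cite{ANNRW18,KNT21}.
Those structures are also trees of data-dependent random partitions, and build on
Matou\v{s}ek's extrapolation argument \cite{Ma97}.

The closest precursor of our partition is the sketch of Bao \etal \cite{BBM25}, which also centers
the data at its coordinate-wise median and rescales the coordinates by exponential variables.
It yields a $c$-ANN with query time about $n^\veps$ in space $n^{O(p/c)\log(1/\veps)}$.
The collision computation in Lemma \ref{lem:label} is the standard one for sampling with shared
exponential variables \cite{BNS13,MJ18}. We apply it to the $p$-th powers of the coordinates, that
is, to the Mazur map into $\ell_1$. Discounting candidates instead of discarding them comes from
searching with lies \cite{RMKWS80} and the weighted majority algorithm \cite{LW94}, and our count
of nodes resembles the one for errata trees \cite{CGL04}. What we add is the combination of these
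ideas, together with a choice of stored point that removes the need for a search radius.

\subsection{Preliminaries}

\paragraph{Conventions.}
We write $\|\cdot\|$ for the $\ell_p$ norm and assume $n\ge2$. Logarithms are to base 2, and iterated
logarithms are taken to be at least 1. As in \cite{BG15}, operations on real numbers, including
powers and random sampling, have unit cost. Probabilities are over the preprocessing, for an
arbitrary fixed query $q$. We denote by $v^*$ a nearest neighbor of $q$ in $V$, and set
$r=\|q-v^*\|$.

\paragraph{Weighted medians.}
A \emph{median} of a weighted list of numbers is a value such that the entries strictly below it
carry at most half the total weight, and so do the entries strictly above it. A median can be
found in linear time.

\section{ANN for $\ell_p$-space via a weighted search tree}\label{sec:tree}

We first describe a random labeling of space under which nearby points usually agree, and then
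build the tree from it. Throughout this section $1\le p<\infty$.

\subsection{Labeling by a random coordinate}

Fix a center $m\in\mathbb R^d$. For $y\in\mathbb R^d$, let $f(y)\in\mathbb R_{\ge0}^{2d}$ list the
positive parts of the coordinates of $y-m$, followed by those of $m-y$. Checking one coordinate at
a time shows that
$$\|f(y)\|=\|y-m\| \qquad\text{and}\qquad \|f(y)-f(z)\|\le\|y-z\|.$$
Draw independent exponential variables $E_1,\dots,E_{2d}$ of mean 1. The \emph{label} $h(y)$ is the
index $j$ maximizing $f(y)_j^p/E_j$, with ties going to the smallest index. It can be computed in
time $O(d)$. If $y\ne m$ then $f(y)_{h(y)}>0$, so the label names a coordinate and tells us whether
$y$ is strictly above or strictly below $m$ in that coordinate.

\begin{lemma}\label{lem:label}
Let $y,z\in\mathbb R^d$ and $D=\max\{\|y-m\|,\|z-m\|\}>0$. Then
$$\Pr[h(y)\ne h(z)]\le p\,\|y-z\|/D.$$
\end{lemma}

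\begin{proof}
Let $l$ and $u$ be the coordinate-wise minimum and maximum of $f(y)$ and $f(z)$, so that
$\|u\|\ge D$ and $\|u-l\|\le\|y-z\|$. Suppose $l_j>0$. Both labels equal $j$ whenever
$l_j^p/E_j>u_k^p/E_k$ for all $k\neq j$. Conditioning on $E_j=t$, this event has probability
$$\int_0^\infty e^{-t}\prod_{k\ne j}e^{-t u_k^p/l_j^p}\,dt
=\frac{l_j^p}{l_j^p+\sum_{k\ne j}u_k^p}\ge\frac{l_j^p}{\|u\|^p}.$$
Summing over $j$, and applying Bernoulli's inequality and the triangle inequality,
$$\Pr[h(y)=h(z)]\ge\Big(\frac{\|l\|}{\|u\|}\Big)^p
\ge1-p\,\frac{\|u\|-\|l\|}{\|u\|}\ge1-p\,\frac{\|y-z\|}{D}.$$
\end{proof}

\subsection{Nearest neighbor search via the labels}

\paragraph{The tree.}
Fix an integer $K\ge1$. Each node is built from a non-empty set $S\subseteq V$ with positive integer
weights. At the root, $S=V$ and every weight is $2^{K-1}$. A node is processed as follows.
\begin{enumerate}
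\item
Let $m$ be the coordinate-wise median of the weighted set $S$. The \emph{pivot} $x$ is a point of
$S$ closest to $m$.
\item
Draw a fresh labeling $h$ with center $m$, and let $\sigma$ be a weighted median of the labels of
$S$. The \emph{side} of a point $y\in\mathbb R^d$ is $\sign(h(y)-\sigma)\in\{-1,0,1\}$.
\item
For each side $b$, form a child from $S\setminus\{x\}$. Points on side $b$ keep their weights, and
all other weights are halved and rounded down. Points of weight zero are dropped, and empty
children are omitted.
\end{enumerate}
The node stores $x$, $m$, $\sigma$ and $E_1,\dots,E_{2d}$.

\paragraph{The query.}
Starting at the root, move to the child given by the side of $q$, until that child does not exist.
Among the pivots of the visited nodes, return the one closest to $q$.

\begin{lemma}\label{lem:tree}
For any integer $T\ge3(\log n+K)$, the tree satisfies
\begin{itemize}
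\item
Depth: Every path from the root has at most $T$ nodes, so a query takes time $O(dT)$.
\item
Size: The tree is built in time and space $O(dnT(2eT/K)^K)$.
\item
Correctness: For any $c\ge1$, the answer is a $c$-ANN with probability at least $1-\frac{2pT}{cK}$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Depth.}
Consider a node of total weight $W$. The points of $S\setminus\{x\}$ on any one side weigh at most
$W/2$. For the sides $\pm1$ this holds by the choice of $\sigma$. The points on side $0$ share a
label, and none of them equals $m$, since such a point would be the pivot. So in some coordinate
they are all strictly above the median, or all strictly below it.

Hence each child weighs at most $\frac34W$. The root weighs $n2^{K-1}$, every node weighs at
least~1, and $(\frac34)^3<\frac12$. So every node has depth at most $3(\log n+K-1)<T$.

\emph{Size.}
Fix $v\in V$ and a depth. A path leading to a node that holds $v$ departs from the side of $v$ fewer
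than $K$ times. It is determined by the positions of these departures and a choice between two
sides at each. So at most $\sum_{j<K}\binom Tj2^j\le(2eT/K)^K$ nodes of this depth hold $v$.
Now sum over points and depths, noting that a node costs $O(d|S|)$.

\emph{Correctness.}
Call a visited node \emph{bad} if $v^*\in S$, $\|q-x\|>cr$ and $h(q)\ne h(v^*)$. Condition on the
random choices made above a given depth. These determine the node visited at that depth, if any,
along with its $S$, $m$ and $x$, while its labeling is still random. If $v^*\in S$ and
$\|q-x\|>cr$, then by the choice of pivot
$$cr<\|q-m\|+\|x-m\|\le\|q-m\|+\|v^*-m\|\le2\max\{\|q-m\|,\|v^*-m\|\}.$$
By Lemma \ref{lem:label}, the node is bad with probability at most $2p/c$. So the expected number
of bad nodes is at most $2pT/c$.

Suppose the answer is not a $c$-ANN. Then every visited pivot is farther than $cr$ from $q$, and in
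particular is not $v^*$. The search ends at an empty child, so the weight of $v^*$ must have been
halved $K$ times on the way, and each halving took place at a bad node. By Markov's inequality, the
probability of $K$ or more bad nodes is at most $2pT/(cK)$.
\end{proof}

It remains to choose $K$.

\begin{theorem}\label{thm:main}
Fix an integer $s\ge2$ and let $\veps=\frac{\log(6es)}{s-1}$. For every $1\le p<\infty$ and every
set $V$ of $n$ points in $\ell_p^d$, there is a data structure, built in time and space
$O(dn^{1+\veps}\log n)$, which returns a $12sp$-ANN in time $O(d\log n)$ with probability at least
$\frac12$. The implied constants depend only on $s$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:tree} with $K=\lceil\frac{\log n}{s-1}\rceil$, $T=3sK$ and $c=12sp$. Then
$\frac{2pT}{cK}=\frac12$ and $(2eT/K)^K=(6es)^K\le 6es\cdot n^{\veps}$.
\end{proof}

Taking $s=9$ gives $\veps<0.9$, and so a $108p$-ANN in space $O(dn^{1.9})$. Larger $s$ makes $\veps$
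arbitrarily small. The best answer from $k$ independent trees fails with probability at most
$2^{-k}$.

\section{ANN with space dependent on the doubling dimension}\label{sec:ddim}

Here we obtain the near-linear space bound of \cite{BG15} for sets of low doubling dimension.
We follow their descent through a hierarchy of nets, which goes back to \cite{KL04}. Our tree
supplies both the starting point and the search at each level. In this section $p>2$ and
$d\ge\log n$.

\paragraph{Nets and links.}
The doubling dimension $\ddim$ is the least number such that every ball in $V$ is covered by
$2^{\ddim}$ balls of half its radius. Consequently, a subset of $V$ whose diameter is at most $C\ge2$
times its minimum distance has $C^{O(\ddim)}$ points. We use the following construction of
Har-Peled and Mendel \cite[Sections 2.1 and 3]{HM06}.

\begin{fact}
In expected time $2^{O(\ddim)}dn\log n$ one can build a compressed tree of size $O(n)$ representing
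nested sets $\cdots\subseteq N_{i+1}\subseteq N_i\subseteq\cdots\subseteq V$, $i\in\mathbb Z$, where
each point of $N_i$ has a parent in $N_{i+1}$. Distinct points of $N_i$ are at distance at least
$11^{i-1}/4$, and every $v\in V$ is within distance $11^i$ of its ancestor $a_i(v)\in N_i$.
\end{fact}

With $O(n\log n)$ jump pointers, $a_i(v)$ can be found in time $O(\log n)$. Given $C\ge3$ and
$y\in N_i$, let $L(y,i)$ be the list of points of $N_i$ within distance $C\cdot11^i$ of $y$. It has
$C^{O(\ddim)}$ points. We say that $y$ is \emph{linked} at level $i$ to the other points of its list.

There are only $C^{O(\ddim)}n$ links. Indeed, for a link $\{y,z\}$ at level $i$, let $j\ge i$ be the
last level containing both points, and say $y\notin N_{j+1}$. Then $y$ determines $j$. Since
$11^{j-1}/4\le C\cdot11^i$, there are $O(\log C)$ choices for $i$, and for each of them
$C^{O(\ddim)}$ choices for $z$. Also, the parents of linked points are equal or linked. So all links
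are found in time $C^{O(\ddim)}dn$ by testing the pairs of siblings and then, recursively, the
children of linked pairs. We keep the lists with more than one point in a hash table.

\begin{theorem}\label{thm:ddim}
There is a data structure for $V$ of size $p^{O(\ddim)}dn\log\log d$ which returns a $48p$-ANN in
time $O(d\log n\,(\log\log n)^2)$ with probability at least $\frac12$. Its expected construction
time is bounded by this size bound plus $2^{O(\ddim)}dn\log n$.
\end{theorem}

\begin{proof}
Let $c=24p$, $C=500c$, $T=3\lceil\log n\rceil+3$ and $J=\lceil\log T\rceil$. First build the tree of
Lemma \ref{lem:tree} on $V$ with $K=1$. It returns an $8pT$-ANN with probability at least $\frac34$.
Each point passes to at most one child, so this tree has at most $n$ nodes and is built in time
$O(dnT)$. Next, for each list with more than one point, build $\lceil\log4J\rceil=O(\log\log d)$
independent copies of the structure of Theorem \ref{thm:main} with $s=2$. Together they return a
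$c$-ANN within the list, with failure probability at most $\frac1{4J}$. The bounds on space and
construction time follow.

Given $q$, let $x$ be the answer of the first tree, and perform at most $J$ rounds as follows.
Let $\rho=\|q-x\|$, and stop if $\rho=0$. Otherwise take the largest integer $i$ with
$11^i\le\rho/(22c)$, and replace $x$ by the answer for $q$ in the list $L(a_i(x),i)$. Stop if the new
distance $\rho'$ exceeds $\rho/11$. We return the last $x$. The total time is $O(J\log J\cdot d\log n)$.

The level $i$ decreases from round to round, so no structure is used twice, and with probability at
least $\frac12$ all the searches succeed. Assume that they do. In each round
$\|x-v^*\|\le2\rho<484c\cdot11^i$, so the list contains $a_i(v^*)$, and therefore
$$\rho'\le c(r+11^i)\le cr+\rho/22.$$
If $\rho'>\rho/11$, this gives $\rho'<2cr=48pr$. If instead all $J$ rounds reduce the distance by a
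factor of at least 11, the final distance is at most $8pTr/11^J\le8pr$.
\end{proof}

The query times in Theorems \ref{thm:main} and \ref{thm:ddim} are both $O(d^2\log n)$ when
$d\ge\log n$, and the two space bounds match or improve the two terms of the minimum in \cite{BG15}.
The additive term in our construction time is the cost of building the hierarchy. That step is also
needed in \cite{BG15}, whose stated time bound counts only the structures attached to the hierarchy.

\paragraph{Comment.}
For large $p$, an embedding into $\ell_\infty$ gives an $O(\log\log d\,\log^{1/p}n)$-ANN \cite{BG15}.
Using it when $p>\log\log n$, and Theorem \ref{thm:main} otherwise, gives approximation
$O(\log\log n)$ for all $p>2$ and $d\le n$. The corresponding bound in \cite{BG15} is
$2^{O(\sqrt{\log\log n})}$.

\end{document}
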